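\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator*{\colim}{\mathsf{colim}}
\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Tang}{\mathcal{T}\mathsf{ang}}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\Flag}{\mathsf{Flag}}
\newcommand{\Sing}{\mathsf{Sing}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\ho}{\mathsf{h}}
\newcommand{\sN}{\mathsf{N}}
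\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\br}[1]{[\![#1]\!]}

\begin{document}

\title{Factorization and homotopy coherence of Khovanov--Rozansky homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Khovanov homology, and more generally Khovanov--Rozansky $\gl_N$ homology, is homotopy coherently functorial. It is induced by a functor from the $\infty$-category of tangles in a thickened surface, and spaces of cobordisms among them, to an $\infty$-category of chain complexes. This functor factorizes over disks in the surface, and the space of lifts with this property is contractible. The proof rests on a codescent theorem, in the spirit of factorization homology for stratified spaces, which presents the $\infty$-category of tangle cobordisms as a colimit of pieces bounded by unlinks. As a consequence, $n$-parameter families of surfaces in four-space induce operations of degree $-n$ on link homology. We exhibit nonzero such operations for every $n$.
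\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This work brings Khovanov homology into the framework of factorization. We show that the Khovanov--Rozansky complex depends on links and their cobordisms in a homotopy coherent manner, and that exactly one such dependence is local. We begin by recalling the two theories and what separates them.

\medskip

Ayala, Francis, and Tanaka \cite{AFT} classify homology theories for stratified spaces by their values on disks. For $3$-manifolds containing a link, their theorem turns an algebraic input into a chain complex for every link. These complexes have two good properties by construction. They are assembled from local pieces, and they are functorial on \emph{spaces} of embeddings, so that any family of links gives a local system of complexes. Those authors hoped for theories akin to Khovanov homology, while observing that Khovanov homology is not an example, as it has no maps for open embeddings. For the quantum knot polynomials, a description by factorization homology has since been given by Costello, Francis, and Gwilliam \cite{CFG}.

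\medskip

Khovanov homology \cite{Kh1} and its $\gl_N$ analogues \cite{KR} are instead defined from a diagram. Bar-Natan \cite{BN} showed that the definition is local in the plane of projection. Cobordisms act up to sign \cite{Ja,BN}. The signs were fixed for $N=2$ in \cite{CMW,Bl}, and functoriality for all $N$ is due to Ehrig, Tubbenhauer, and Wedrich \cite{ETW}. These proofs check a finite list of movie moves, which accounts for one-parameter families of surfaces, and they yield functors to a homotopy category. A coherent functor must account for families of every dimension, and no finite list of moves does that.

Coherence is needed whenever one takes homotopy colimits of link complexes, as in a chain-level form of the $4$-manifold invariants of Morrison, Walker, and Wedrich \cite{MWW}. The closest earlier result known to us is that of Liu, Mazel-Gee, Reutter, Stroppel, and Wedrich \cite{LMRSW}, who construct a braided monoidal $(\infty,2)$-category of complexes of Soergel bimodules. This provides coherence for braids. Its objects have no duals, so it does not address isotopies or cobordisms of links.

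\medskip

The problem has to be posed with some care. Over a field, homology is a functor to complexes with zero differential. It is coherent for a trivial reason, and all higher families act by zero. The lift one wants is the local one. We now describe what this means, together with the contents of the paper, which has three parts after a section of recollections.

\medskip

In the first part we set up locality and prove the main theorem. Let $\Sigma$ be a compact oriented surface and $P\subset\partial\Sigma$ a finite set of signed points. Write $\Tang(\Sigma,P)$ for the $\infty$-category of oriented tangles in $\Sigma\times\RR$ with boundary $P$ and spaces of oriented cobordisms among them. Write $\cK(\Sigma,P)$ for the $\infty$-category of bounded complexes of $\gl_N$ webs and foams in $\Sigma$. For a disjoint union of disks $\bD\subset\Sigma$ there are variants of both. In $\Tang^{\bD}$, all crossings and all moves take place inside $\bD$. In $\cK^{\bD}$, morphisms are tensor products of morphisms in the separate disks. There are such variants for every flag $\sigma$ of nested unions of disks, and the empty flag gives back the original two $\infty$-categories. The known theory consists of functors to homotopy categories $\br{-}\colon\Tang^\sigma\to\ho\cK^\sigma$, natural in $\sigma$.

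\begin{definition*}[Definition \ref{def.lift}]
A \emph{local lift} of Khovanov--Rozansky homology is a lift, natural in the flag $\sigma$, in the diagram
\[
\xymatrix{
&&\cK^\sigma\ar[d]\\
\Tang^\sigma\ar[rr]_-{\br{-}}\ar@{-->}[urr]^-{F^\sigma}&&\ho\cK^\sigma~.
}
\]
\end{definition*}

\begin{theorem*}[Theorem \ref{main}]
For every $N\geq 2$ and every $(\Sigma,P)$, the space of local lifts is contractible. In particular, there is a canonical functor of $\infty$-categories
\[
F\colon\Tang(\Sigma,P)\longrightarrow\cK(\Sigma,P)
\]
which induces the Khovanov--Rozansky functor on homotopy categories.
\end{theorem*}

The theorem holds over the integers, and also equivariantly. The case $N=2$ is Khovanov homology.

\medskip

The second part contains the geometric input, which does not mention link homology. Theorem \ref{codescent} states that tangle cobordisms are obtained, as a colimit over disks in $\Sigma$, from those cobordisms whose piece over each disk is bounded by an unlink. It plays the role that the colimit over disks plays in \cite{AFT}, and the method of proof, by hypercovers after Dugger and Isaksen \cite{DI}, is taken from there. Since the homology of an unlink is concentrated in degree zero, the relevant mapping spaces are discrete on each piece, and so coherence there is automatic.

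The idea that trivial tangles are too rigid to leave any choice is Bar-Natan's \cite[\S8]{BN}. Its form for braids is due to Rouquier \cite{Ro} and is central to \cite{LMRSW}. The new step is to show that these rigid pieces control families of surfaces of every dimension.

\medskip

In the last part we draw consequences. The functor $F$ is compatible with gluing surfaces (Corollary \ref{gluing}), and it gives invariants of families. Write $C(L)$ for the $\gl_N$ complex of a link $L\subset\RR^3$, and $\Cob(L,L')$ for the space of cobordisms in $\RR^3\times[0,1]$.

\begin{cor*}[Corollaries \ref{families} and \ref{alln}]
The complexes $C(L)$ form a local system on the space of links, and there are chain maps
\[
\mathsf{C}_*\bigl(\Cob(L,L')\bigr)\longrightarrow\Hom\bigl(C(L),C(L')\bigr)
\]
extending the usual cobordism maps, compatible with composition up to coherent homotopy. For every $N\geq 2$ and $n\geq 1$, some $n$-parameter family of cobordisms induces a nonzero map of degree $-n$ on rational $\gl_N$ homology.
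\end{cor*}

The basic example is a small handle carried once around a component of the $(2,4)$ torus link. It acts through the dot-sliding operator of \cite{BS,GH}, which thereby acquires a four-dimensional meaning.

\medskip

Our results concern $\Sigma\times\RR$, and in particular $\RR^3$. We do not prove coherent invariance under the rotations of $S^3$, nor do we construct a braided structure on $\cK$. A chain-level form of \cite{MWW} needs such additional structure.

\begin{remark*}
We follow \cite{HTT,HA} for $\infty$-categories, and we present them by simplicial spaces as in \cite{Re}. We write $\sN\mathcal{C}$ for the complete Segal space of $\mathcal{C}$. A map of simplicial spaces is a \emph{categorical equivalence} if it induces an equivalence on maps into every complete Segal space. Simplicial sets are regarded as levelwise discrete simplicial spaces. All limits and colimits are homotopy limits and colimits. Complexes are graded cohomologically.
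\end{remark*}

\section{Recollections}

\subsection{Tangles and cobordisms}\label{sec.tangles}

Fix a compact oriented surface $\Sigma$, a closed collar of $\partial\Sigma$, and a finite set $P\subset\partial\Sigma$ of signed points. The last two coordinates of $\Sigma\times\RR\times\RR$ are called \emph{height} and \emph{time}. Let $\Psi$ be the space of oriented smooth surfaces $W\subset\Sigma\times\RR\times\RR$ such that
\begin{itemize}
\item the time function $\tau\colon W\to\RR$ is proper, and
\item over the collar, $W$ is the standard product surface on $P$ at height zero.
\end{itemize}
As in \cite[\S2]{GRW}, a surface is close to $W$ if, over a long compact interval of time, it is the graph of a small normal section of $W$. We write $W_t=\tau^{-1}(t)$. This is a tangle when $t$ is a regular value.

For real numbers $t_0\leq\dots\leq t_p$, the surfaces for which all $t_i$ are regular values form an open subset of $\Psi$. Let $X_p$ be the disjoint union of these open sets over all such tuples. This defines a simplicial space $X$, in which the times are discrete parameters.

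Stretching time identifies a summand of $X_p$, up to weak equivalence, with the space of compact cobordisms over $[t_0,t_p]$ having the $t_i$ as regular levels. By isotopy extension, $X$ is then a Segal space; these are the standard arguments of \cite{GRW,CaSc}. Its objects are pairs $(t,T)$ of a time and a tangle. The space of morphisms from $(s,T)$ to $(t,T')$ is the space $\Cob(T,T')$ of cobordisms if $s<t$, the space of isotopies if $s=t$, and empty otherwise. A \emph{cylinder} is a morphism $(s,T)\to(t,T)$ given by a product cobordism.

\begin{definition}
The $\infty$-category $\Tang(\Sigma,P)$ is obtained from the one presented by $X$ by inverting the cylinders.
\end{definition}

\begin{lemma}\label{mapping}
The space of morphisms from $T$ to $T'$ in $\Tang(\Sigma,P)$ is $\Cob(T,T')$.
\end{lemma}

\begin{proof}
Put $y_n=(t+n,T')$. The presheaf $\colim_n\Map(-,y_n)$, formed along cylinders, sends $(s,T)$ to $\Cob(T,T')$. So it inverts cylinders. The map to it from $\Map(-,y_0)$ is a sequential colimit of maps which the localization inverts. It is therefore the presheaf represented by $y_0$ on the localization.
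\end{proof}

\subsection{Foams and link homology}

Fix $N\geq 2$. Fix a ground ring $\Bbbk$, which is $\ZZ$, or $\QQ$, or the graded ring of symmetric polynomials in $N$ variables over one of these.

The $\gl_N$ webs in a disk, and the foams between them, form graded $\Bbbk$-linear categories with free morphism modules, compatible with planar gluing \cite{RW,ETW}. We call this grading the \emph{quantum} grading. An oriented curve is a web with label $1$. Foams over a general surface are taken modulo isotopy and the \emph{local relations}, meaning those linear relations which hold over a disk; compare \cite{QW}.

We use the following facts about link homology, and no others until \S\ref{sec.handle}. They are in \cite{ETW}; see also \cite[\S2]{MWW} for integer coefficients.

\begin{theorem}[Khovanov--Rozansky, Ehrig--Tubbenhauer--Wedrich]\label{classical}
A tangle $T$ with generic projection has a bounded complex of webs $\br{T}$, obtained by replacing each crossing with a two-term complex. With the normalization that is invariant under all three Reidemeister moves, the following hold.
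\begin{enumerate}
\item Planar isotopies act by their traces. Each Reidemeister move, birth, death, and saddle acts by a homogeneous chain map of cohomological degree zero. This map is supported in the disk where the move occurs, and it depends only on the oriented local picture.
\item The two sides of each movie move of \cite{CS} act by chain maps which are homotopic within the disk where the move occurs.
\item Let $T$ and $T'$ be tangles over a disk with the same boundary. Up to a quantum shift, the complex $\Hom(\br{T},\br{T'})$ is the complex $C(L)=\Hom(\emptyset,\br{L})$ of the link $L$ formed from $T'$ and the reflection of $T$.
\item If $L$ is an unlink, then $C(L)$ is homotopy equivalent to a free $\Bbbk$-module placed in cohomological degree zero.
\end{enumerate}
\end{theorem}

We turn quantum-graded complexes into spaces as follows. For such a complex $H$, let $|H|$ be the disjoint union, over all quantum degrees $d$, of the Dold--Kan spaces of the truncations $\tau^{\leq 0}H^{(d)}$. For $i>0$, the group $\pi_i$ of any component is a summand of $\mathsf{H}^{-i}(H)$. Hence
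\begin{equation}\label{discrete}
\text{$|H|$ has contractible components whenever $\mathsf{H}^{<0}(H)=0$.}
\end{equation}
The assignment $H\mapsto|H|$ is lax monoidal. So it carries graded dg categories to Kan-enriched categories, strictly functorially.

\begin{definition}
The $\infty$-category $\cK(\Sigma,P)$ has as objects the bounded complexes of formal sums of webs in $\Sigma$ with boundary $P$. Its mapping spaces are $|\Hom(C,C')|$.
\end{definition}

\section{Factorization}

In this section we define local lifts and show that they exist uniquely, granting one result whose proof occupies \S\ref{sec.codescent}.

\subsection{Disk systems}

Let $W\in\Psi$, and let $q\colon W\to\Sigma\times\RR$ forget the height. Call $(x,t)$ \emph{plain} if $q^{-1}(x,t)$ is empty, or if it is a single point at which $\tau$ is a submersion and the curve $W_t$ is not vertical. Put
\[
\Sing_t(W)=\{x\in\Sigma\mid (x,t)\text{ is not plain}\}~.
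\]
Because $q$ is proper, plainness is an open condition on $(W,x,t)$. So $\Sing_t(W)$ is compact, and it misses the collar. Away from this set, the levels of $W$ project to embedded curves which move by an isotopy. For generic $W$ and $t$, it is the set of crossings.

\begin{definition}
A \emph{disk system} $\bD$ is a finite, possibly empty, disjoint union of smooth closed disks in the complement of the collar of $\Sigma$. We write $\bD\leq\bD'$ if $\bD=\bD'$ or $\bD\subset\inte\bD'$. A \emph{flag} is a finite, possibly empty, totally ordered set of disk systems. The poset $\Flag$ has a morphism $\sigma'\to\sigma$ whenever $\sigma\subset\sigma'$.

A surface $W$ is \emph{$\bD$-planar at time $t$} if $\Sing_t(W)\subset\inte\bD$ and the projection of $W_t$ is transverse to $\partial\bD$. It is \emph{$\sigma$-planar} at time $t$ if it is $\bD$-planar at that time for each $\bD\in\sigma$.
\end{definition}

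Let $X^\sigma\subset X$ consist of those $(W;t_0,\dots,t_p)$ for which $W$ is $\sigma$-planar at all times in $[t_0,t_p]$. This is levelwise an open subspace. Planarity is unaffected by reparametrizing time, so \S\ref{sec.tangles} applies to $X^\sigma$. Inverting cylinders gives an $\infty$-category $\Tang^\sigma$ of $\sigma$-planar tangles and spaces of $\sigma$-planar cobordisms. This is a functor of $\sigma\in\Flag$, whose value on the empty flag is $\Tang(\Sigma,P)$.

\subsection{Local complexes}

\begin{construction}[The $\infty$-categories $\cK^\sigma$]
Let $\sigma$ be a nonempty flag with least member $\bD$. Let $\cA^\sigma$ be the space of compact oriented $1$-manifolds $\Gamma\subset\Sigma\smallsetminus\inte\bD$ which are standard over the collar, have their remaining endpoints on $\partial\bD$, and are transverse to the boundary of each member of $\sigma$.

A \emph{$\sigma$-web} is a web in $\Sigma$ which agrees outside $\bD$ with some $\Gamma\in\cA^\sigma$. A \emph{$\sigma$-foam} is a foam in $\Sigma\times[0,1]$ which agrees outside $\bD\times[0,1]$ with the trace of a path in $\cA^\sigma$. For a homotopy class $\gamma$ of paths, let $\Hom_\gamma(w,w')$ be spanned by the $\sigma$-foams from $w$ to $w'$ whose path lies in $\gamma$, modulo isotopy through $\sigma$-foams and the local relations inside $\bD$. Then
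\begin{equation}\label{tensor}
\Hom_\gamma(w,w')~\cong~\bigotimes_{D\subset\bD}\Hom\bigl(\gamma_*(w\cap D),\,w'\cap D\bigr)~.
\end{equation}
Here $D$ runs over the components of $\bD$, and $\gamma_*$ moves a web by an isotopy of $D$ which extends the motion of its endpoints. No ambiguity arises, since configuration spaces of points on a circle have trivial $\pi_2$.

An object of $\cK^\sigma$ is a diagram $\Gamma\in\cA^\sigma$ together with a bounded complex $C$ of formal sums of $\sigma$-webs extending $\Gamma$, with differential lying over the constant path. The mapping spaces are
\[
\Map_{\cK^\sigma}(C,C')~=~\coprod_\gamma\,\bigl|\Hom_\gamma(C,C')\bigr|~.
\]
For the empty flag put $\cK^\emptyset=\cK(\Sigma,P)$.

If $\sigma\subset\sigma'$, then $\sigma'$-webs are $\sigma$-webs and $\sigma'$-foams are $\sigma$-foams. So $\sigma\mapsto\cK^\sigma$ is a strict functor from $\Flag$ to Kan-enriched categories.
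\end{construction}

\begin{construction}[The functors to homotopy categories]
Consider the $\sigma$-planar tangles with generic projection, equipped with the auxiliary choices that define $\br{T}$. These choices are an order of the crossings and small neighborhoods of them inside each member of $\sigma$. Take isotopy classes of $\sigma$-planar cobordisms as morphisms. By Lemma \ref{mapping}, the resulting category is equivalent to $\ho\Tang^\sigma$, naturally in $\sigma$.

A generic $\sigma$-planar cobordism is a movie all of whose moves occur inside the least member of $\sigma$. By Theorem \ref{classical}(1), it gives a chain map over the path $\gamma$ of its outer diagrams. A generic isotopy of $\sigma$-planar cobordisms changes this movie by movie moves inside the same disks and by interchanges of distant moves. By Theorem \ref{classical}(2), it does not change the homotopy class of the chain map.

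These formulas do not depend on $\sigma$. We obtain a natural transformation of functors on $\Flag$:
\[
\br{-}\colon\Tang^\sigma\longrightarrow\ho\cK^\sigma~.
\]
\end{construction}

\subsection{Local lifts}

\begin{definition}\label{def.lift}
The space of \emph{local lifts} is the fiber, over $\br{-}$, of the map between spaces of natural transformations
\[
\Map_{\Flag}\bigl(\Tang^\bullet,\cK^\bullet\bigr)\longrightarrow\Map_{\Flag}\bigl(\Tang^\bullet,\ho\cK^\bullet\bigr)~.
\]
\end{definition}

\begin{theorem}\label{main}
The space of local lifts is contractible.
\end{theorem}

The proof compares each $\Tang^\sigma$ with pieces on which there is no choice to make. Suppose $W$ is $\bD$-planar throughout $[s,t]$, where $s\leq t$ are regular values. Each component $D$ of $\bD$ then determines a link
\[
L_D(W;s,t)~=~W\cap\bigl(\partial(D\times[s,t])\times\RR\bigr)~\subset~S^2\times\RR~\subset~S^3~,
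\]
where $\RR$ is the height. For $s=t$ we take this link to be the double of the tangle over $D$.

\begin{definition}\label{def.simple}
Say $W$ is \emph{$\bD$-simple on $[a,b]$} if there are a neighborhood $U$ of $W$ in $\Psi$ and an open interval $J\supset[a,b]$ such that each $W'\in U$ satisfies both of the following:
\begin{itemize}
\item $W'$ is $\bD$-planar throughout $J$;
\item $L_D(W';s,t)$ is an unlink, for all regular values $s\leq t$ in $J$ and all components $D$ of $\bD$.
\end{itemize}
\end{definition}

We allow $a=b$, and $a$ and $b$ need not be regular values. Simplicity is open in $W$, and it passes to subintervals.

For flags $\rho$ and $\sigma$, write $\rho\prec\sigma$ if $\rho$ is nonempty and each member of $\rho$ lies in the interior of each member of $\sigma$. In that case $\rho\cup\sigma$ is a flag. Let
\[
S^{\rho,\sigma}~\subset~X^{\rho\cup\sigma}~\subset~X^\sigma
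\]
consist of those $(W;t_0,\dots,t_p)\in X^\sigma$ for which $W$ is $\bD$-simple on $[t_0,t_p]$ for every $\bD\in\rho$. This is levelwise open in $X$, and it is functorial in $\rho$ and $\sigma$.

\begin{theorem}[Codescent]\label{codescent}
For each flag $\sigma$, the map of simplicial spaces
\[
\colim_{\rho\prec\sigma}S^{\rho,\sigma}\longrightarrow X^\sigma
\]
is a categorical equivalence.
\end{theorem}

This is proved in \S\ref{sec.codescent}. The other ingredient is the following.

\begin{lemma}[Rigidity]\label{rigid}
For $\rho\prec\sigma$, the projection from the pullback along $\br{-}$,
\[
S^{\rho,\sigma}\underset{\sN\ho\cK^{\rho\cup\sigma}}{\times}\sN\cK^{\rho\cup\sigma}\longrightarrow S^{\rho,\sigma}~,
\]
is a levelwise equivalence.
\end{lemma}

\begin{proof}
Let $\bD$ be the least member of $\rho$. Let $(W;s,t)$ be a $1$-simplex of $S^{\rho,\sigma}$, possibly degenerate. After a small perturbation of $W$, we may assume it is generic. Let $\gamma$ be the path of its diagrams outside $\bD$.

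By (\ref{tensor}) and Theorem \ref{classical}(3), the complex $\Hom_\gamma(\br{W_s},\br{W_t})$ is a quantum shift of a tensor product of link complexes. The links are the $L_D(W;s,t)$, up to reflection. They are unlinks, so by Theorem \ref{classical}(4) this complex has cohomology only in degree zero. By (\ref{discrete}), the component of $\Map_{\cK^{\rho\cup\sigma}}(\br{W_s},\br{W_t})$ which contains $\br{W}$ is contractible. Taking $s=t$, the same holds for the component of each identity morphism.

Now let $\mathcal{C}$ be any $\infty$-category, and consider the fibers of $\sN\mathcal{C}\to\sN\ho\mathcal{C}$.
\begin{itemize}
\item Over a vertex $x$, the fiber is the classifying space of the identity component of $\Map(x,x)$.
\item Over an edge $f\colon x\to y$, the fiber maps to the product of the fibers over $x$ and $y$. The fiber of this map is the component of $f$ in $\Map(x,y)$.
\item Over a higher simplex, the fiber is an iterated fiber product of the preceding ones, by the Segal condition.
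\end{itemize}
Over simplices that come from $S^{\rho,\sigma}$, all of these are contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The functor $\br{-}$ inverts cylinders, and a morphism of $\cK^\sigma$ is invertible as soon as its homotopy class is. So the space $\Lambda$ of local lifts is also the space of natural lifts of $X^\bullet\to\sN\ho\cK^\bullet$ to $\sN\cK^\bullet$.

Let $\cJ\subset\Flag\times\Flag$ be the full subposet of pairs $(\rho,\sigma)$ with $\rho\prec\sigma$. There are functors $p,u\colon\cJ\to\Flag$ given by
\[
p(\rho,\sigma)=\sigma\qquad\text{and}\qquad u(\rho,\sigma)=\rho\cup\sigma~,
\]
and there is a natural transformation $u\to p$. The functor $p$ is a coCartesian fibration: a coCartesian morphism discards members of $\sigma$ and keeps $\rho$. So left Kan extension along $p$ is computed by colimits over fibers. Theorem \ref{codescent} then says that $p_!S\to X^\bullet$ is a categorical equivalence at each flag. By adjunction, $\Lambda$ is the space of natural lifts of
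\[
S\longrightarrow p^*\sN\ho\cK^\bullet\qquad\text{to}\qquad p^*\sN\cK^\bullet~.
\]

Let $\Lambda'$ be the space of natural lifts of $S\to u^*\sN\ho\cK^\bullet$ to $u^*\sN\cK^\bullet$. By Lemma \ref{rigid}, it is the space of sections of an equivalence of $\cJ$-diagrams. So it is contractible.

Restriction along $S\to u^*X^\bullet$ gives a map $\Lambda\to\Lambda'$. Composition with $u^*\cK^\bullet\to p^*\cK^\bullet$ gives a map $\Lambda'\to\Lambda$. The composite $\Lambda\to\Lambda'\to\Lambda$ is homotopic to the identity, because a local lift is natural for $u\to p$. Thus $\Lambda$ is a retract of a contractible space.
\end{proof}

We write $F^\sigma$ for the resulting functors, and $F=F^\emptyset$.

\section{Codescent for tangle cobordisms}\label{sec.codescent}

We now prove Theorem \ref{codescent}. A principle about stalks reduces it to a statement about a single surface. Descent along the time axis reduces that to a statement about a single time. There it becomes a question about small disks, which we answer for all surfaces outside a set of infinite codimension.

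\subsection{Stalks}

Let $B$ be a topological space, and let $\cX$ be the $\infty$-topos of hypercomplete sheaves of spaces on $B$. Equivalences in $\cX$ are detected on stalks \cite[\S A.3]{HA}. The functor sending an open set to its weak homotopy type carries hypercovers to colimits \cite[Theorem 1.3]{DI}. It therefore extends to a colimit-preserving functor $\Pi$ from $\cX$ to spaces.

\begin{lemma}\label{stalks}
Let $Y\to Y'$ be a map of simplicial objects of $\cX$ which is a categorical equivalence on each stalk. Then $\Pi Y\to\Pi Y'$ is a categorical equivalence.
\end{lemma}

\begin{proof}
The Segal and completeness conditions are expressed by finite limits. So they make sense in $\cX$, where they define an accessible localization $L$ of simplicial objects.

Let $b\in B$. Both the stalk functor $b^*$ and its right adjoint preserve finite limits, and hence complete Segal objects. It follows that $b^*$ commutes with localization. So $LY\to LY'$ is an equivalence on each stalk, and is therefore an equivalence.

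The right adjoint of $\Pi$ also preserves complete Segal objects. So $\Pi$ carries maps inverted by $L$ to categorical equivalences.
\end{proof}

\subsection{Descent in time}

Fix a dense subset $R\subset\RR$. For an open set $O\subset\RR$, let $N(O)$ be the simplicial set of tuples $t_0\leq\dots\leq t_p$ in $R$ with $[t_0,t_p]\subset O$. For an open cover $\cU$ of $O$, let $N^{\cU}(O)\subset N(O)$ consist of the tuples for which $[t_0,t_p]$ lies in a member of $\cU$.

\begin{lemma}\label{time}
\leavevmode
\begin{enumerate}
\item The inclusion $N^{\cU}(O)\to N(O)$ is a categorical equivalence.
\item Let $i\mapsto O_i$ be an order-preserving map from a poset to the open subsets of $O$. Suppose that the subposet $\{i\mid t\in O_i\}$ is weakly contractible for each $t\in O$. Then $\colim_iN(O_i)\to N(O)$ is a categorical equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $O$ is an interval. Consider the finite subsets $E\subset R\cap O$ in which any two consecutive elements span an interval lying in a member of $\cU$. Since $R$ is dense, these are cofinal among all finite subsets of $R\cap O$. Categorical equivalences are closed under filtered colimits. So it suffices to treat the intersection $K$ of $N^{\cU}(O)$ with the simplex spanned by one such $E$.

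This $K$ contains the spine of the simplex, and it is a union of faces spanned by runs of consecutive elements. Adjoin the maximal such faces from left to right. Each meets the union of its predecessors in the face spanned by a nonempty run. The spines of these faces glue in the same pattern, and each face is categorically equivalent to its spine. By induction, the spine of $E$ is categorically equivalent to $K$, as it is to the whole simplex.

(2) Let $\mathcal{C}$ be an $\infty$-category. We have $N(V)\cap N(V')=N(V\cap V')$ for open sets $V$ and $V'$. So for any open cover $\cU$ of an open set $V$, the simplicial set $N^{\cU}(V)$ is the levelwise colimit of the \v{C}ech diagram. By (1), the presheaf $V\mapsto\Map(N(V),\sN\mathcal{C})$ is then a sheaf on $O$.

This sheaf is hypercomplete, because $O$ has finite covering dimension \cite[\S\S7.2.1, 7.2.3]{HTT}. By hypothesis, the map of sheaves $\colim_iO_i\to O$ is an equivalence on stalks. So our sheaf carries it to an equivalence.
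\end{proof}

\subsection{Tame surfaces}

\begin{definition}
A surface $W\in\Psi$ is \emph{tame} if
\begin{enumerate}
\item[(T1)] every critical point of $\tau$ has finite Milnor number;
\item[(T2)] the map $q\colon W\to\Sigma\times\RR$ has finite fibers;
\item[(T3)] for every $t$, the set $\Sing_t(W)$ has only finitely many accumulation points.
\end{enumerate}
We write $\Psi^{\sf tame}\subset\Psi$ for the subspace of tame surfaces.
\end{definition}

\begin{lemma}\label{tame}
For each open set $U\subset\Psi$, the inclusion $U\cap\Psi^{\sf tame}\to U$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
Consider a map of pairs $(D^k,\partial D^k)\to(U,U\cap\Psi^{\sf tame})$. Over the interior of $D^k$, perturb it to be smooth, as in \cite[\S2]{GRW}, and then to be generic in the sense of multijet transversality \cite[II.4]{GG}. The perturbation can be supported off the collar, where the surfaces are already plain. It can be taken so small, and tending to zero at $\partial D^k$, that it is a homotopy in $U$ relative to $\partial D^k$. It remains to see that every member of a generic $k$-parameter family is tame.

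For (T1), function germs of infinite Milnor number have infinite codimension \cite{To}. So a generic family avoids them.

For (T2), asking that $r$ distinct points have the same image under $q$ imposes $3(r-1)$ conditions on $2r+k$ variables. There are no solutions once $r>k+3$.

For (T3), let $B_t\subset\Sigma$ be the set of projections of
\begin{enumerate}
\item[(a)] critical points of $\tau$ in $W_t$;
\item[(b)] points of $W_t$ at which the vertical direction is tangent to $W$;
\item[(c)] pairs of distinct points of $W_t$, neither of type (a) or (b), which have the same projection and at which the projected curves are tangent.
\end{enumerate}
Types (a) and (b) impose two conditions on a point of $W$. Type (c) imposes four conditions on a pair of points. Asking that $m$ such events, over distinct points of $\Sigma$, occur at the same time imposes $m-1$ further conditions. So $B_t$ has at most $k+1$ elements.

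Near a point $x\notin B_t$, the projection of $W_t$ consists of finitely many immersed branches through $x$, which are pairwise transverse. So $x$ is not an accumulation point of $\Sing_t(W)$.
\end{proof}

\subsection{Small disks}

The next result is the geometric core of the proof. It must cover the levels of all nearby surfaces, whose diagrams over a fixed disk can be far from generic. We handle them by projecting in a different direction.

\begin{prop}\label{small}
Let $W$ be tame, let $t\in\RR$, and let $V$ be a neighborhood of $\Sing_t(W)$ in $\Sigma$. Then there is a disk system $\bD\subset V$ for which $W$ is $\bD$-simple on $[t,t]$.
\end{prop}

\begin{proof}
Choose coordinates on $\Sigma$ centered at a point $x\in\Sing_t(W)$. Call a round disk $D$ centered at $x$ \emph{admissible} if $\partial D$ misses $\Sing_t(W)$ and is transverse to the projection of $W_t$. By (T3) the set $\Sing_t(W)$ is countable, so by Sard's theorem almost every radius is admissible. We will prove the following claim.
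\begin{itemize}
\item[($*$)] If $D$ is admissible and sufficiently small, then $L_D(W';s,s')$ is an unlink for all $W'$ near $W$ and all regular values $s\leq s'$ near $t$.
\end{itemize}
Granting this, choose disjoint such disks in $V$ about the accumulation points of $\Sing_t(W)$. Then choose further disjoint such disks about the finitely many points which remain. The surface $W$ is planar at time $t$ for the resulting disk system. Planarity is an open condition, so the proposition follows.

\smallskip
\noindent\emph{Step 1: separating the sheets.}
By (T2), the fiber $q^{-1}(x,t)$ is a finite set of points $w$, which have distinct heights. Choose small closed disks $\Delta_w\subset W$ about them, with disjoint ranges of height. If $D$ is small, then every point of $W$ over $D$ with time near $t$ lies in the interior of some $\Delta_w$. The same holds for $W'$ near $W$, with the corresponding disks $\Delta'_w\subset W'$.

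Spheres of constant height therefore split $L_D(W';s,s')$ into sublinks, one for each $w$. It suffices to show that each of these is an unlink. So fix $w$, and write $\Delta=\Delta_w$.

\smallskip
\noindent\emph{Step 2: a new projection.}
We choose a linear projection $\pi\colon\RR^2\times\RR\to\RR^2$ of the space coordinates along a nonvertical direction, and we specify how small $\Delta$ is to be. There are two cases.

Suppose $w$ is a regular point of $\tau$. Choose the direction not tangent to $W_t$ at $w$. Take $\Delta$ so small that it contains no critical point and that $W_t\cap\Delta$ is an arc embedded by $\pi$. Put $\Delta_0=\emptyset$.

Suppose $w$ is a critical point. Then the tangent plane of $W$ at $w$ lies in the time slice, and we choose the direction transverse to this plane. By (T1) and finite determinacy, $\tau$ is a polynomial in suitable coordinates on $W$ centered at $w$. Take $\Delta$ to be a small round disk in these coordinates. Then $\pi$ embeds $\Delta$, after forgetting time, and $w$ is the only critical point in $\Delta$. By the conical structure of real algebraic sets \cite[\S2]{Mi}, the set $W_t\cap\Delta$ consists of $w$ and finitely many arcs from $w$ to $\partial\Delta$, each transverse to all concentric circles. Once $D$ has been chosen, let $\Delta_0\subset\Delta$ be a smaller concentric disk lying over $\inte D$.

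In both cases, let $G$ be the part of $W_t\cap(\Delta\smallsetminus\inte\Delta_0)$ which lies over $D$. It is a finite union of arcs, none of which has both ends on $\Delta_0$. So the planar set
\[
K=\pi(G\cup\Delta_0)
\]
is a disjoint union of arcs and at most one disk with whiskers.

\smallskip
\noindent\emph{Step 3: routing the endpoints.}
The image $Q=\pi(D\times\RR)$ is a strip. Its edges are the images of two vertical lines in the wall $\partial D\times\RR$, which we call the \emph{contour}. Over the interior of $Q$, the wall has two sheets. After a slight change of the direction of $\pi$, no endpoint of $G$ lies on the contour. Then $K\subset\inte Q$.

For each endpoint $e$ of $G$ on the wall, choose an arc $\alpha_e\subset Q$ from $\pi(e)$ to $\partial Q$ which smoothly continues $\pi(G)$ and otherwise misses $K$. These arcs can be chosen pairwise disjoint. Indeed, the components of $K$ have disjoint disk neighborhoods. The marked points on one such disk can be joined to $\partial Q$ by disjoint arcs missing the other disks. Each of the remaining regions still meets $\partial Q$, so we may continue with the next disk.

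\smallskip
\noindent\emph{Step 4: removing all crossings.}
Let $W'$ be near $W$, and let $r$ be any time near $t$. Let $T_r$ be the part of $W'_r\cap\Delta'$ lying over $D$. The function $\tau$ has no critical points along $G$, and $G$ is transverse to the wall and to $\partial\Delta_0$. So $T_r$ consists of a part inside the disk $\Delta'_0$ corresponding to $\Delta_0$, and a part $C^1$-close to $G$.

The projection $\pi$ embeds $T_r$. In the regular case this is because $T_r$ is $C^1$-close to $G$. In the critical case it is because $\pi$ embeds all of $\Delta'$. Adjust the arcs $\alpha_e$ near their initial points, continuously in $r$, so that they continue $\pi(T_r)$. They remain disjoint from each other and from the rest of $\pi(T_r)$.

Now drag each endpoint of $T_r$ along its own sheet of the wall, over $\alpha_e$, to the contour. This is an ambient isotopy of $D\times\RR$ which depends continuously on $r\in[s,s']$, so it does not change the link type. Afterwards, the tangles at times $s$ and $s'$ project injectively to $Q$, with images $\pi(T_s)\cup\bigcup\alpha_e$ and $\pi(T_{s'})\cup\bigcup\alpha_e$. Their endpoints are on the contour and do not move with time.

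Each of these two tangles is therefore isotopic, relative to its endpoints, into the flat disk spanning the contour. So the link is isotopic to one lying on an embedded $2$-sphere in $S^3$. Such a link is an unlink, which proves ($*$).
\end{proof}

\subsection{Proof of codescent}

\begin{proof}[Proof of Theorem \ref{codescent}]
In each simplicial degree, $X^\sigma$ and $S^{\rho,\sigma}$ are disjoint unions of open subsets of $\Psi$. So they define simplicial sheaves on $B=\Psi^{\sf tame}$. By Lemma \ref{tame}, applying $\Pi$ to these sheaves recovers the original simplicial spaces. Both $\Pi$ and the stalk functors preserve colimits. By Lemma \ref{stalks}, it then suffices to check the assertion on the stalk at a tame surface $W$.

Let $R$ be the set of regular values of $W$, which is dense. Let $O\subset\RR$ be the open set of times at which $W$ is $\sigma$-planar. The stalk of $X^\sigma$ is $N(O)$.

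Let $O_\rho\subset O$ be the open set of those $t$ for which $W$ is $\bD$-simple on $[t,t]$ for all $\bD\in\rho$. Let $\cU$ be the cover of $O_\rho$ by those open intervals $J\subset O$ which serve in Definition \ref{def.simple} for all $\bD\in\rho$ and some neighborhood of $W$. The stalk of $S^{\rho,\sigma}$ is $N^{\cU}(O_\rho)$. By Lemma \ref{time}(1), its inclusion into $N(O_\rho)$ is a categorical equivalence, and this inclusion is natural in $\rho$.

By Lemma \ref{time}(2), it remains to show that the poset
\[
\{\rho\prec\sigma\mid t\in O_\rho\}
\]
is weakly contractible for each $t\in O$. It is the poset of nonempty finite chains in another poset $I_t$. The elements of $I_t$ are the disk systems $\bD$ which lie in the interior of each member of $\sigma$, and for which $W$ is $\bD$-simple on $[t,t]$. So it suffices to show that $I_t$ is weakly contractible.

Every member of $\sigma$ and every element of $I_t$ contains $\Sing_t(W)$ in its interior. Given finitely many elements of $I_t$, apply Proposition \ref{small} to the intersection $V$ of their interiors and those of the members of $\sigma$. This yields a lower bound for them in $I_t$. So $I_t$ is nonempty and cofiltered, and hence weakly contractible.
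\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Examples of coherent invariants}

In this section we record the gluing law for $F$ and the invariants it assigns to families. We then compute one of them.

\subsection{Gluing}

Let $\Sigma_1,\dots,\Sigma_r\subset\Sigma$ be disjoint compact subsurfaces missing the collar. Let $\Gamma$ be an embedded oriented diagram in their complement, with boundary $P$ on $\partial\Sigma$ and $P_j$ on $\partial\Sigma_j$. Choose collars of the $\Sigma_j$ compatible with $\Gamma$. Gluing with $\Gamma$ gives the horizontal functors below.

\begin{cor}\label{gluing}
The following diagram of $\infty$-categories canonically commutes:
\[
\xymatrix{
\prod_j\Tang(\Sigma_j,P_j)\ar[r]\ar[d]_-{\prod F}&\Tang(\Sigma,P)\ar[d]^-F\\
\prod_j\cK(\Sigma_j,P_j)\ar[r]&\cK(\Sigma,P)~.
}
\]
\end{cor}

\begin{proof}
By Lemma \ref{mapping}, the upper left term is the $\infty$-category of tangles over $\Sigma'=\bigsqcup_j\Sigma_j$. By Theorem \ref{codescent} for $\Sigma'$, it suffices to compare the two composites on the simplicial spaces $S^{\rho,\emptyset}$ of $\Sigma'$, naturally in $\rho$.

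There, both composites factor naturally through the $\infty$-category $\cK^\rho$ of $\Sigma$. One does so by way of the functor $F^\rho$ for $\Sigma$. The other does so by way of the functors $F^{\rho_j}$ for the $\Sigma_j$, where $\rho_j$ is the trace of $\rho$ on $\Sigma_j$. By Theorem \ref{classical}(1), these two factorizations lift the same functor to $\ho\cK^\rho$. By Lemma \ref{rigid}, the space of such natural lifts is contractible.
\end{proof}

\subsection{Families of links and surfaces}

Take $\Sigma$ to be a disk and $P=\emptyset$, so that tangles are links in $\RR^3$.

\begin{cor}\label{families}
The complexes $C(L)$ form a local system on the space of links in $\RR^3$. There are chain maps
\[
\mathsf{C}_*\bigl(\Cob(L,L');\Bbbk\bigr)\longrightarrow\Hom\bigl(C(L),C(L')\bigr)~,
\]
which carry $n$-chains to maps of cohomological degree $-n$. They are compatible with composition up to coherent homotopy, and on $\mathsf{H}_0$ they give the usual cobordism maps.
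\end{cor}

\begin{proof}
Compose $F$ with the dg functor $\Hom(\emptyset,-)$. Restricting to a summand of $X_0$ gives the local system. The chain maps are adjoint, under the Dold--Kan correspondence, to the maps induced on the mapping spaces of Lemma \ref{mapping}.
\end{proof}

In particular, the $n$-th homology of the space of surfaces in $\RR^3\times(-\infty,0]$ bounding $L$ maps to the $\gl_N$ homology of $L$ in degree $-n$.

\subsection{A traveling handle}\label{sec.handle}

Now take $\Bbbk=\QQ$. A dot at a point of a $1$-labeled edge acts by an operator $x$, with $x^N=0$. By the neck-cutting relation, a small planar handle on a $1$-labeled sheet acts by $\pm Nx^{N-1}$.

Let $\beta$ be the $2$-strand crossing whose complex is $\mathbf{1}\to B$, in degrees $0$ and $1$. Here $\mathbf{1}$ is the identity web, and $B$ is the web with one $2$-labeled edge. Let $L$ be the closure of $\beta^4$, which is a $(2,4)$ torus link, and let $L_1$ be one of its components. For $p\in L_1$, let $W_p\in\Cob(L,L)$ be the product cobordism with a small trivial handle attached at $p$. Using the blackboard framing to position the handle, we obtain a loop
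\[
\omega\colon L_1\longrightarrow\Cob(L,L)~,\qquad p\mapsto W_p~.
\]

\begin{prop}\label{handle}
The loop $\omega$ induces a nonzero map $\mathsf{H}^4C(L)\to\mathsf{H}^3C(L)$.
\end{prop}

\begin{proof}
We first reduce to a local computation. Choose points $p_0$ and $p_1$ on the closure arc of $L_1$, just below and just above the braid. Define three disk systems, with $\bE\leq\bD_1$ and $\bE\leq\bD_2$.
\begin{itemize}
\item The system $\bE$ consists of a disk about the braid and small disks about $p_0$ and $p_1$.
\item The system $\bD_1$ is a single disk which contains $\bE$ and meets $L$ in the braid $\beta^4$.
\item The system $\bD_2$ consists of a slightly larger disk about the braid and a thin disk about the closure arc from $p_1$ to $p_0$.
\end{itemize}
The loop $\omega$ is the concatenation of a path $\omega_1$ of $\bD_1$-planar cobordisms, running through the braid from $p_0$ to $p_1$, and a path $\omega_2$ of $\bD_2$-planar cobordisms, running back. The common endpoints are $\bE$-planar.

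Over each of these disks, $L$ is a braid or an arc, whose double is an unlink. Let $\sigma$ be a nonempty subflag of $\{\bE,\bD_1\}$ or of $\{\bE,\bD_2\}$. By (\ref{tensor}) and (\ref{discrete}), the endomorphisms of $\br{L}$ in $\cK^\sigma$ over the constant path have contractible components. So the identifications
\[
F^\sigma(L)\simeq\br{L}\qquad\text{and}\qquad F^\sigma(W_{p_i})\simeq\pm Nx_{p_i}^{N-1}
\]
are unique, and are therefore compatible as $\sigma$ varies. For the same reason, the image of $\omega_i$ may be computed using \emph{any} chain homotopy between its endpoints which is supported in $\bD_i$. In $\bD_2$ the two dots lie on a single arc, so we take the zero homotopy.

It remains to find a homotopy in $\bD_1$. Write $x_1,x_2$ for dots at the bottom of the braid and $x_1',x_2'$ for dots at the top, with $x_1=x_{p_0}$ and $x_1'=x_{p_1}$. The complex of $\beta^4$ is homotopy equivalent to the standard minimal complex (see, e.g., \cite{Kh2})
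\[
\mathbf{1}\longrightarrow B\xrightarrow{~x_1-x_1'~}B\xrightarrow{~x_1-x_2'~}B\xrightarrow{~x_1-x_1'~}B~,
\]
in degrees $0$ through $4$. Let $h$ be the identity of $B$ from degree $2$ to degree $1$ and from degree $4$ to degree $3$, and zero otherwise. Since $x_1=x_1'$ on $\mathbf{1}$, we have $dh+hd=x_1-x_1'$. Therefore
\[
g~=~N\sum_{a+b=N-2}x_1^a\,(x_1')^b\,h
\]
is a homotopy between $Nx_1^{N-1}$ and $N(x_1')^{N-1}$. So, up to sign, $\omega$ acts by the closure of $g$.

On closing up the braid, $x_i'$ becomes $x_i$, and $B$ becomes the cohomology of the variety of pairs of orthogonal lines in $\mathbb{C}^N$:
\[
A~=~\QQ[x_1,x_2]\Big/\Bigl(\sum_{a+b=N-1}x_1^ax_2^b\,,~\sum_{a+b=N}x_1^ax_2^b\Bigr)~.
\]
The last differential becomes zero, and the one before it becomes $x_1-x_2$. Hence
\[
\mathsf{H}^4C(L)=A\qquad\text{and}\qquad\mathsf{H}^3C(L)=A/(x_1-x_2)=\QQ[x]/(x^{N-1})~.
\]
The closure of $g$ sends $1\in A$ to $N(N-1)x^{N-2}$, which is nonzero.
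\end{proof}

\begin{cor}\label{alln}
For each $n\geq 1$ there are a link $L^{(n)}$ and a class in $\mathsf{H}_n\bigl(\Cob(L^{(n)},L^{(n)});\QQ\bigr)$ which acts nontrivially on the $\gl_N$ homology of $L^{(n)}$. In particular, $F$ does not factor through the homotopy category of $\Tang$.
\end{cor}

\begin{proof}
Let $L^{(n)}$ be the union of $n$ copies of $L$ over disjoint disks. Consider the family of cobordisms over the $n$-torus in which the $n$ handles travel independently. By Corollary \ref{gluing} and the K\"unneth theorem, its fundamental class acts, up to sign, by the $n$-th tensor power of the operator of Proposition \ref{handle}. This is nonzero.
\end{proof}

\end{document}
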